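\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\defi}[1]{{\upshape\sffamily #1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}[1]{\underline{#1}}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\cone}{cone}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Approximate feasibility in single-exponential time]{Approximate feasibility of high-multiplicity partitioning problems in single-exponential time}
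\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 90C27, 90C10, 68Q27}
\keywords{Bin packing, high multiplicity, integer cones, flatness}

\begin{abstract}
Bin packing with $m$ weights and binary multiplicities requires time doubly exponential in $m$, assuming the Exponential Time Hypothesis (ETH). We show that if one extra bin is allowed, then time $m^{O(m)}$ times a polynomial is enough. The packing that we find is in fact optimal for all but an arbitrarily small proportion of the multiplicity vectors. This follows from a general theorem: an integer program in non-negative variables, with $m$ equations and arbitrary coefficients, can be solved up to an error of $\eps$ times the largest coefficient, with no loss in the objective, in time $(m/\eps)^{O(m)}$ times a polynomial. The columns may be given implicitly, as the lattice points of polytopes of dimension $O(m)$. Under ETH the factor $m^{O(m)}$ is optimal, both for integer programs and for vector bin packing.
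\end{abstract}

\maketitle

\section{Introduction}

A partitioning problem has high multiplicity when it involves few kinds of objects and very many objects of each kind. One then expects feasibility to be governed by linear inequalities, up to an error that does not grow with the multiplicities. Raicu \cite{Ra} proves such a criterion, with explicit correction terms, for $n$ weights of equal multiplicity and $n$ bins, and asks what happens for $m$ weights with arbitrary large multiplicities. His examples show that the corrections are unavoidable, since linear inequalities do not detect divisibility. We determine how much more work is needed to make the error as small as one likes.

The standard example is \defi{bin packing}. We are given non-zero rational weights $w_1,\dots,w_m\in[0,1]^\rho$ and multiplicities $\ul d=(d_1,\dots,d_m)$, written in binary. A bin may hold any collection of balls whose total weight is at most $1$ in each coordinate. We write $\OPT(\ul d)$ for the least number of bins that hold $d_i$ balls of weight $w_i$ for all $i$. The classical problem has $\rho=1$, and for arbitrary $\rho$ one speaks of \defi{vector bin packing}. Throughout, $L$ denotes the length of the input.

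For $\rho=1$, McCormick, Smallwood and Spieksma \cite{MSS} found a polynomial algorithm when $m=2$, and Goemans and Rothvoss \cite{GR} did so for every fixed $m$. Koana and Kumabe \cite{KK} recently proved fixed-parameter tractability, and Jansen, Ohnesorge and Schumacher \cite{JOS} obtained the running time $2^{2^{O(m)}}L^{O(1)}$. Under ETH the double exponential is necessary \cite{JOP1}.

Allowing one extra bin does not make the problem polynomial. Every constant additive error is NP-hard to achieve, and the additive gap of the configuration linear program is unbounded \cite{OAI}. The algorithm of Jansen and Solis-Oba \cite{JS} uses $\OPT+1$ bins, but it too runs in time $2^{2^{O(m)}}L^{O(1)}$, and to our knowledge no better dependence on $m$ was known. We remove one exponential.

\begin{theorem}\label{thm:packing}
For $0<\eps\le 1/2$, there is a deterministic algorithm that runs in time $(m/\eps)^{O(m)}L^{O(1)}$ and packs every instance of vector bin packing into at most $\OPT(\ul d)+1$ bins. For each choice of weights, the set of $\ul d\in\Z_{\ge0}^m$ for which its packing is not optimal has upper density at most $\eps$.
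\end{theorem}

Here density is measured in the cubes $[0,n]^m$ as $n\to\infty$, and a packing is given by listing the distinct bins with their multiplicities.

Theorem~\ref{thm:packing} is a consequence of a statement about integer programs. Let $P_1,\dots,P_\tau\subset\R^p$ be rational polytopes given by inequalities, each with a rational affine map $(a,c):\R^p\to\R^m\times\R$. Let $\A$ be the disjoint union of the sets $P_i\cap\Z^p$. We call its elements \defi{columns}, so that a column $\alpha$ has a vector $a(\alpha)\in\Q^m$ and a \defi{cost} $c(\alpha)\in\Q$. When $p=0$ this is an explicit list of columns. We write $\|\cdot\|$ for the maximum norm, and assume that the vectors are scaled so that
\[
\|a(\alpha)\|\le1\quad\text{for all }\alpha\in\A.
\]
Every function $f$ on $\A$ is extended linearly to $x\in\R^\A$, by $f(x)=\sum_\alpha x_\alpha f(\alpha)$.

\begin{theorem}\label{thm:main}
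Given $\A$, a rational polyhedron $Q\subset\R^m$, a number $\gamma\in\Q$, and $0<\eps\le1/2$, one can in deterministic time
\begin{equation}\label{eq:time}
(m/\eps)^{O(m)}\,(p+2)^{O(p)}\,L^{O(1)}
\end{equation}
do one of the following:
\begin{enumerate}
\item find $z\in\Z_{\ge0}^\A$ such that $c(z)\le\gamma$ and $\|a(z)-q\|\le\eps$ for some $q\in Q$;
\item correctly report that no $z\in\Z_{\ge0}^\A$ satisfies $c(z)\le\gamma$ and $a(z)\in Q$.
\end{enumerate}
\end{theorem}

The error is a fraction $\eps$ of the size of \emph{one} column, no matter how many columns are added up. This is why the problem cannot be solved by rounding the columns.

\begin{example}\label{ex:rounding}
Let $m=1$, let $K$ be a large even integer, and take the two columns $1$ and $1-1/K$, with $Q=\{n-1/2\}$ for an integer $n\ge1$. If $n\ge K/2$ then there is an exact solution. If $n\le K/8$ then every combination misses $Q$ by at least $1/4$. The obstruction is that the total number of columns must be an integer, while the linear relaxation confines it to a short interval containing no integer.
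\end{example}

For $\eps=0$, the problem in Theorem~\ref{thm:main} contains the integer cone problem of \cite{GR}, which under ETH requires doubly exponential time \cite{KLMPS}. For an explicit integer matrix with entries at most $\Delta$ in absolute value and a single integral target, the choice $\eps=1/(2\Delta)$ gives an exact solution. Thus we recover the dependence $(m\Delta)^{O(m)}$ of Eisenbrand and Weismantel \cite{EW}, and extend it to coefficients of arbitrary precision. Solutions with error $\eps\Delta$ were studied by Brinkop, Chen, Chen, Jansen and Zhang \cite{BCCJZ}. They treat explicit matrices, in time doubly exponential in $m$, and they also allow upper bounds on the variables, which we do not.

For the problem considered in \cite{Ra} we obtain a test of any desired accuracy, valid for all multiplicities.

\begin{corollary}\label{cor:raicu}
Suppose that $d$ balls of each of the weights $w_1\ge\dots\ge w_n$ are to be placed in $n$ bins of capacities $C_1,\dots,C_n$, with $d$ balls per bin. In time $(n/\eps)^{O(n)}L^{O(1)}$ one can either determine that this is infeasible, or find an assignment that exceeds no capacity by more than $\eps(w_1-w_n)$.
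\end{corollary}

The dependence on $m$ in our theorems cannot be improved.

\begin{theorem}\label{thm:optimal}
Assume ETH and let $\eps=1/2$. Neither the problem of Theorem~\ref{thm:main} with $p=0$, nor vector bin packing with $\OPT+1$ bins, can be solved in time $m^{o(m)}L^{O(1)}$.
\end{theorem}

The proof of Theorem~\ref{thm:main} shows that Example~\ref{ex:rounding} is typical. After a few columns are set aside, either the linear relaxation can be rounded with error $\eps$, or there is an integer-valued function of the columns that takes few values on it. We branch on the value of this function, as in Lenstra's algorithm \cite{Le}. The main point is that although there are exponentially many variables, the number of branches at each step is polynomial in $m\log(m/\eps)$, and the branching stops after $O(m)$ steps.

The closest structural result is that of Jansen, Ohnesorge and Pirotton \cite{JOP2}, who show for $\rho=1$ that with one extra bin, $O(m)$ distinct bins suffice. Lemma~\ref{lem:few} combines their idea of exchanges with summable errors with the pigeonhole argument of Eisenbrand and Shmonin \cite{ES}. We also use barycentric spanners \cite{AK}, and dual lattice vectors as certificates of distance \cite{Ha,Ba}.

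\bigskip
\noindent{\bf Organization.} Section~\ref{sec:strategy} describes the algorithm and fixes the constants. Its steps are carried out in Sections~\ref{sec:light}--\ref{sec:depth}, the last of which completes the proof of Theorem~\ref{thm:main}. The remaining results are deduced in Section~\ref{sec:applications}, and Section~\ref{sec:open} lists some questions.

\section{Proof strategy for Theorem~\ref{thm:main}}\label{sec:strategy}

We call a computation \defi{fast} if it takes time \eqref{eq:time}. A number is \defi{short} if its encoding length is polynomial in $L+m\log(m/\eps)$, and ``polynomially many'' refers to the same quantity. We write $e_\alpha$ for the standard basis of $\R^\A$. We may assume that $1/\eps$ is an integer.

\begin{lemma}\label{lem:normal}
It suffices to prove Theorem~\ref{thm:main} when $Q=\{b\}$ is a point, the first coordinate $b_1$ is a positive integer, and the first coordinate of each $a(\alpha)$ is $1$.
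\end{lemma}

\begin{proof}
A solvable system of $r$ equations in $n$ non-negative integer variables, whose data are integers of absolute value at most $\Delta$, has a solution with entries at most $n(r\Delta)^{2r+1}$ \cite{Pa}. Since $\log|\A|$ is polynomial in $L$, we can compute a short integer $M_0$ such that if an exact solution exists, then there is one with $\sum z_\alpha\le M_0$.

Let $D$ be a common denominator of the affine maps. Consider the following new columns, with the cost written last:
\[
(1,0,a(\alpha);\,c(\alpha))\ \ (\alpha\in\A),\qquad (1,0,0;\,0),\qquad (1,1,-q/M_0;\,0).
\]
Here $q$ runs over $Q\cap[-M_0,M_0]^m\cap D^{-1}\Z^m$. Let $b=(2M_0,M_0,0)$. If the original problem has an exact solution, then so does the new one. Conversely, a solution of the new problem with error $\eps<1$ uses exactly $M_0$ columns of the third kind. Its columns of the first kind therefore add up to within $\eps$ of an average of points of $Q$. The construction replaces $m$ by $m+2$ and $p$ by $\max(p,m)$, which does not affect \eqref{eq:time}.
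\end{proof}

From now on we work in this setting, and we let
\[
M=b_1+1,\qquad \delta=\eps/4,\qquad R=3m.
\]
Let $N$ be the least positive integer for which
\begin{equation}\label{eq:N}
2^{N-2R}>(2NG+1)^R,\quad\text{where }H=4N^2/\delta\text{ and }G=R(H+1).
\end{equation}
Then $2R+2\le N=O(m\log(m/\eps))$, so $2^{O(N)}=(m/\eps)^{O(m)}$. We also define
\begin{equation}\label{eq:constants}
W=4N^6,\qquad E=10m^2H,\qquad U=5mEW,\qquad T=4R^2U.
\end{equation}
The integers $H,G,W,E,U,T$ are all bounded by a polynomial in $m/\eps$.

The heart of the proof is the following special case, in which every column that is used at all is used many times.

\begin{theorem}\label{thm:heavy}
Let $b'\in\Q^m$ and $\gamma'\in\Q$ be short, with $b'_1\le b_1$. Call $z\in\Z_{\ge0}^\A$ \defi{acceptable} if $\|a(z)-b'\|\le4\delta$ and $c(z)\le\gamma'$. There is a fast algorithm that either gives up or finds an acceptable vector. It does not give up if there exists $z^*\in\Z_{\ge0}^\A$ such that
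\begin{equation}\label{eq:zstar}
\|a(z^*)-b'\|\le2\delta,\qquad c(z^*)\le\gamma',\qquad z^*_\alpha\ge T\text{ whenever }z^*_\alpha\ne0.
\end{equation}
\end{theorem}

The algorithm explores a tree. Along a branch it constructs functions $g_1,g_2,\dots:\A\to\Z$ and auxiliary functions $h_1,h_2,\dots:\A\to\Q$, in the following way.

\begin{definition}\label{def:admissible}
Suppose that $g_l,h_l$ are defined for $l\le k$, where $0\le k<2m$. A function
\[
\psi=\xi\cdot a+t_1h_1+\dots+t_kh_k
\]
is \defi{admissible} if $\|\xi\|_1\le H$, $0\le t_l<1$, and all entries of $\xi$ and $t$ are multiples of $1/(GM)$. To such a function we associate
\[
g=\lfloor\psi+1/2\rfloor,\qquad \theta=g-\psi,\qquad h=\xi\cdot a+\theta.
\]
The next pair $g_{k+1},h_{k+1}$ will always be of this form.
\end{definition}

We have $|\theta|\le1/2$, $|h|\le H+1$ and $|g|\le G$. With the evident indexing,
\begin{equation}\label{eq:triangular}
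g_i=h_i+\sum_{l<i}t_{il}h_l,\qquad h_i=\xi_i\cdot a+\theta_i.
\end{equation}
It follows that $h_1,\dots,h_k$, and all admissible functions, are linear functions with short coefficients of
\[
v=(a,c,g_1,\dots,g_k).
\]
This vector has at most $R$ coordinates.

A \defi{node of depth $k$} consists of such functions $g_1,\dots,g_k$, short integers $\nu_1,\dots,\nu_k$, and a set $X\subseteq\A$ cut out by polynomially many short linear inequalities in $v$. Its \defi{relaxation} is
\[
\Pi=\{x\in\R^X_{\ge0}:\ \|a(x)-b'\|\le3\delta,\ \ c(x)\le\gamma',\ \ g_i(x)=\nu_i\text{ for }i\le k\}.
\]
Membership of $x\ge0$ in $\Pi$ depends only on $v(x)$, and every $x\in\Pi$ satisfies $\sum x_\alpha\le M$. For the analysis we fix $z^*$ as in \eqref{eq:zstar}, if it exists. We call a node \defi{good} if $z^*$ is supported on $X$ and lies in $\Pi$. The root, with $k=0$ and $X=\A$, is then good.

Although $X$ is large, linear programming over $\Pi$ is fast. Optimizing a linear function of $v$ over $X$ amounts to solving, for each $P_i$, an integer program in at most $p+2m$ variables. Indeed, the integer $g_l$ is determined by $-1/2<g_l-\psi_l\le1/2$. By \cite{Ka}, an integer program in $n$ variables takes time $n^{O(n)}$ times a polynomial. We may also append a coordinate $|\theta|$ to $v$, by treating the two signs of $\theta$ separately.

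Given this oracle, the ellipsoid method \cite[Chapter~6]{GLS} solves optimization and separation for $\cone(v(X))$, and for its intersection with, or Minkowski difference from, an explicit polyhedron. It also writes any given point of the cone as a non-negative combination of linearly independent generators. The answers are short, with a bound that depends on the size of the generators and of the query, and not on the inequalities defining $X$. We use these facts without further comment.

The proof of Theorem~\ref{thm:main} now runs as follows.
\begin{itemize}
\item[{\bf Step 1.}] We enumerate the possible contributions of the columns of small multiplicity. This reduces Theorem~\ref{thm:main} to Theorem~\ref{thm:heavy}.
\item[{\bf Step 2.}] At each node we discard columns, until every remaining column has multiplicity at least $U$ in some point of $\Pi$. Good nodes stay good.
\item[{\bf Step 3.}] We try to round a point of $\Pi$. If this fails, we find a function $g$ which is not always an integer on $\Pi$ and which varies little there. We create a child for each of its possible integer values.
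\item[{\bf Step 4.}] We show that on a branch of good nodes, rounding fails fewer than $2m$ times.
\end{itemize}

\section{Columns of small multiplicity}\label{sec:light}

This section carries out {\bf Step 1}. We first show that few columns need to have small multiplicity.

\begin{lemma}\label{lem:few}
Let $s_0=\lceil 2m\log_2(12Tm^2/\delta)\rceil$. For each $z\in\Z_{\ge0}^\A$ there is $z'\in\Z_{\ge0}^\A$, with $\|a(z')-a(z)\|\le\delta$ and $c(z')\le c(z)$, that has at most $s_0$ entries strictly between $0$ and $T$.
\end{lemma}

\begin{proof}
Suppose that $z$ has $s>s_0$ such entries. The $2^s$ subset sums of the corresponding vectors $a(\alpha)$ lie in a cube of side $s$. Divide each side into $\lceil2^{s/m}\rceil-1\ge2^{s/m}/2$ equal parts. Two of the sums fall in the same small cube. Their difference gives a non-zero vector $y$ with entries in $\{0,\pm1\}$, supported on these $s$ columns, such that $\|a(y)\|\le2s2^{-s/m}$.

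After changing the sign of $y$ if necessary, we have $c(y)\le0$. Add $y$ to $z$ repeatedly until one of the $s$ entries reaches $0$ or $T$. This takes fewer than $T$ additions and decreases $s$. We continue until $s\le s_0$. Since $s2^{-s/(2m)}\le2m$, the total change in $a(z)$ is at most
\[
2T\sum_{s>s_0}s2^{-s/m}\le4Tm\sum_{s>s_0}2^{-s/(2m)}\le12Tm^2\,2^{-s_0/(2m)}\le\delta.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:list}
Let $S=s_0T$. There is a fast construction of a list of $(m/\eps)^{O(m)}$ vectors in $\Z_{\ge0}^\A$ with the following property. For each $y\in\Z_{\ge0}^\A$ with $\sum y_\alpha\le S$, some $y'$ in the list satisfies $\|a(y')-a(y)\|\le\delta$ and $c(y')\le c(y)$.
\end{lemma}

\begin{proof}
Divide $[-1,1]^m$ into closed cubes of side $\delta/S$. In each cube that contains the vector of some column, select a column of least cost. For each $j\le S$ and each grid point $\sigma\in[-S,S]^m$, find by dynamic programming a cheapest multiset of $j$ selected columns for which the lower corners of the cubes add up to $\sigma$, if there is one. These multisets form the list.

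Given $y$, assign each of its columns to a cube containing it, and let $j$ and $\sigma$ be the resulting count and sum of corners. The corresponding $y'$ costs no more than $y$, and both $a(y)$ and $a(y')$ lie in $\sigma+[0,\delta]^m$.
\end{proof}

\begin{proof}[Proof that Theorem~\ref{thm:heavy} implies Theorem~\ref{thm:main}]
For each $y'$ in the list, apply Theorem~\ref{thm:heavy} with $b'=b-a(y')$ and $\gamma'=\gamma-c(y')$. If an acceptable $z$ is found, return $z+y'$. If none is ever found, report infeasibility.

Suppose that an exact solution exists. Apply Lemma~\ref{lem:few} to it, and write the result as $y+z^*$, where $y$ consists of the entries smaller than $T$. Choose $y'$ for this $y$ as in Lemma~\ref{lem:list}. Then $z^*$ satisfies \eqref{eq:zstar}, so an acceptable vector is found.
\end{proof}

\section{Discarding columns}\label{sec:discard}

We turn to {\bf Step 2}, and fix a node. Let $V$ be the linear span of $v(X)$. A \defi{spanner} is a subset $B\subseteq X$ such that the vectors $v(\beta)$, $\beta\in B$, form a basis of $V$ in which every $v(\alpha)$, $\alpha\in X$, has coordinates in $[-2,2]$.

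To find one, start with any basis in $v(X)$, and make an exchange whenever some column has a coordinate outside $[-2,2]$. Each exchange at least doubles the absolute value of the determinant, computed in a fixed set of coordinates onto which $V$ projects isomorphically. All of these determinants are short non-zero rationals, so there are polynomially many exchanges.

\begin{proposition}\label{prop:discard}
There is a fast procedure that shrinks $X$, keeps a good node good, and ends either with $\Pi=\emptyset$, or with a spanner $B$ and points $x^\beta\in\Pi$ satisfying $x^\beta_\beta\ge2RU$ for all $\beta\in B$. In the second case,
\begin{equation}\label{eq:heavy}
\max_{x\in\Pi}x_\alpha\ge U\quad\text{for every }\alpha\in X.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $\Pi\ne\emptyset$, and compute a spanner $B$. Write $\Pi=\{x\ge0:v(x)\in K_0\}$, where $K_0$ is an explicit polyhedron, and let $K=K_0-\cone(v(X))$. A point $x^\beta$ as in the statement exists if and only if $2RU\cdot v(\beta)\in K$.

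If this fails for some $\beta\in B$, we find a short linear form $\pi$ with $\sup_K\pi<2RU\cdot\pi(v(\beta))$. We regard $\pi$ as a function on columns. It is non-negative on $X$, because the supremum is finite. Since $0\in K$, we may normalize it so that $\pi(\beta)=1$. Then $\pi(x)<2RU$ for all $x\in\Pi$. We replace $X$ by
\[
X'=\{\alpha\in X:\pi(\alpha)\le1/(2R)\}
\]
and start again. At a good node, each $\alpha$ in the support of $z^*$ satisfies $T\pi(\alpha)\le\pi(z^*)<2RU$. By \eqref{eq:constants} it belongs to $X'$, so the node stays good.

To bound the number of repetitions, suppose that $v(X')$ still spans $V$. Expand $v(\beta)$ in a basis from $v(X')$ whose determinant has the largest absolute value. Applying $\pi$ shows that some coefficient has absolute value at least $2$. The largest determinant for $X'$ is therefore at most half of that for $X$. As $\dim V$ drops at most $R$ times, there are polynomially many repetitions.

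It remains to prove \eqref{eq:heavy}. The average $\bar x$ of the points $x^\beta$ has $\bar x_\beta\ge2U$ for each $\beta\in B$. Given $\alpha\in X$, write $v(\alpha)=\sum\lambda_\beta v(\beta)$ with $|\lambda_\beta|\le2$. Then $\bar x+U(e_\alpha-\sum\lambda_\beta e_\beta)$ lies in $\Pi$, and its entry at $\alpha$ is at least $U$.
\end{proof}

If $\Pi=\emptyset$ we abandon the node. If $X=\emptyset$ and $\Pi=\{0\}$, then $0$ is acceptable. In the next section we assume that neither of these occurs.

\section{Rounding or branching}\label{sec:round}

The purpose of this section is to prove the following alternative, which is {\bf Step 3}. We keep the spanner $B$ and the points $x^\beta$ from Proposition~\ref{prop:discard}.

\begin{theorem}\label{thm:dichotomy}
There is a fast procedure that finds one of the following:
\begin{enumerate}
\item[(a)] a vector $z\in\Z_{\ge0}^X$, which is acceptable if the node is good;
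\item[(b)] an admissible $\psi$ and a point $x'\in\Pi$ such that $g(x')\notin\Z$ and
\begin{equation}\label{eq:flat}
\sum_{\alpha\in X}x_\alpha|\theta(\alpha)|\le W\quad\text{for all }x\in\Pi.
\end{equation}
\end{enumerate}
\end{theorem}

We first prove a version in which $\theta$ is controlled on at most $N$ prescribed columns. We then show that a suitable choice of these columns controls all the others.

\subsection{Rounding on a few columns}

The next lemma is a form of a familiar transference principle, compare \cite{Ha}. We write $|\cdot|_2$ for the Euclidean norm.

\begin{lemma}\label{lem:lattice}
Let $F$ be a rational matrix with $n$ linearly independent columns, and let $y\in\Q^n$. In time $2^{O(n)}$ times a polynomial, one can find either $\bar y\in\Z^n$ with $|F(\bar y-y)|_2<1$, or a vector $\omega$ such that
\[
|\omega|_2\le n^{3/2},\qquad q:=F^{\mathsf T}\omega\in\Z^n,\qquad q\cdot y\notin\Z.
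\]
\end{lemma}

\begin{proof}
We use two results on lattices of rank at most $n$. Shortest and closest vectors can be found deterministically in time $2^{O(n)}$ times a polynomial \cite{MV}. The covering radius of a lattice, multiplied by the length of a shortest non-zero vector of its dual, is at most $n/2$ \cite{Ba}.

Let $\Lambda=F\Z^n$. Compute a Korkine--Zolotarev basis $\omega_1,\dots,\omega_n$ of the dual lattice $\Lambda^*$. This is a size-reduced basis in which each Gram--Schmidt vector $\tilde\omega_i$ is a shortest non-zero vector of the projection of $\Lambda^*$ orthogonal to $\omega_1,\dots,\omega_{i-1}$. Let $j\ge0$ be maximal such that $|\tilde\omega_i|_2\le n$ for all $i\le j$. Then $|\omega_i|_2\le n^{3/2}$ for $i\le j$. If $\omega_i\cdot Fy\notin\Z$ for one of these indices, we return $\omega_i$.

Otherwise there is $y_0\in\Z^n$ such that $F(y-y_0)$ is orthogonal to $\omega_1,\dots,\omega_j$. If $j=n$ then $y=y_0$. If $j<n$ then $F(y-y_0)$ lies in the span of the lattice $\Lambda\cap\{\omega_1,\dots,\omega_j\}^\perp$. The shortest non-zero dual vector of this lattice has length $|\tilde\omega_{j+1}|_2>n$, so its covering radius is less than $1/2$. A closest vector computation gives $\bar y$.
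\end{proof}

An \defi{anchor} is a triple $(\alpha,u,x)$, where $\alpha\in X$, $x\in\Pi$, and $u$ is an integer with $8N^5\le u\le x_\alpha$. Note that $u\le M$. The triples $(\beta,2RU,x^\beta)$ with $\beta\in B$ are anchors, which we call \defi{basic}.

\begin{lemma}\label{lem:attempt}
Let $(\alpha_j,u_j,x^j)$, $j=1,\dots,n$, be a list of $n\le N$ anchors that includes the basic ones, with repetitions allowed. There is a fast procedure that finds either a vector as in Theorem~\ref{thm:dichotomy}(a), or an admissible $\psi$ and $x'\in\Pi$ such that $g(x')\notin\Z$ and
\begin{equation}\label{eq:local}
u_j|\theta(\alpha_j)|\le4N^3\quad\text{for }j=1,\dots,n.
\end{equation}
\end{lemma}

\begin{proof}
For $y\in\R^n$ write $[y]=\sum_jy_je_{\alpha_j}$. Let $x^\circ$ minimize the cost on $\Pi$, and put $\varphi=c(x^\circ)\le\gamma'$. Let $\hat x$ be the average of the points $x^j$, so that $\hat x\ge[u]/N$.

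\smallskip\noindent\emph{The point $x'$.}
Write $(x^\circ+\hat x)/2=[u]/(2N)+r$, where $r\ge0$. By Carath\'eodory's theorem, we may replace $r$ by a non-negative vector with at most $R$ non-zero entries, without changing $v(r)$. Let $z^0=\lfloor r\rfloor$. The coordinates of $v(r-z^0)$ in the basis $v(B)$ have absolute value at most $2R$. We add them to the entries of $u/(2N)$ at the basic anchors, and call the result $y$. Since $u_j\ge8RN$, we have $y_j\ge u_j/(4N)$ for all $j$. The vector $x'=z^0+[y]$ has the same image under $v$ as $(x^\circ+\hat x)/2$. Hence
\begin{equation}\label{eq:center}
x'\in\Pi,\qquad c(x')\le(\varphi+\gamma')/2.
\end{equation}
We apply Lemma~\ref{lem:lattice} to $y$ and to the matrix defined by
\[
Fw=\Bigl(\bigl(4Nw_j/u_j\bigr)_{j\le n},\ \ (4/\delta)\,a([w]),\ \ \bigl(h_l([w])\bigr)_{l\le k}\Bigr).
\]

\smallskip\noindent{\bf Case 1:} we obtain $\bar y$.
Let $w=\bar y-y$ and $z=z^0+[\bar y]=x'+[w]$. We have
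\[
|w_j|<u_j/(4N),\qquad\|a([w])\|<\delta/4,\qquad|h_l([w])|<1.
\]
Thus $z\in\Z_{\ge0}^X$ and $\|a(z)-b'\|\le4\delta$. Each $g_l([w])=g_l(z)-\nu_l$ is an integer. By \eqref{eq:triangular} and induction on $l$, it follows that $g_l([w])=h_l([w])=0$ for all $l\le k$.

Suppose that the node is good. To bound the cost of $z$, consider
\[
x''=(z^*+\hat x)/2-2[w].
\]
It is non-negative, it has $g_l(x'')=\nu_l$, and $\|a(x'')-b'\|\le(2\delta+3\delta)/2+\delta/2=3\delta$. So either $x''\in\Pi$ or $c(x'')>\gamma'$, and in both cases $c(x'')\ge\varphi$. As $c(x'')\le\gamma'-2c([w])$, we get $c([w])\le(\gamma'-\varphi)/2$. Together with \eqref{eq:center} this gives $c(z)\le\gamma'$, so $z$ is acceptable.

\smallskip\noindent{\bf Case 2:} we obtain $\omega$ and $q$.
Splitting $\omega$ according to the three blocks of $F$, we get vectors $\xi$ and $t$ such that $\|\xi\|_1\le(4/\delta)\sqrt m\,N^{3/2}\le H$, and such that $\psi=\xi\cdot a+\sum t_lh_l$ satisfies
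\[
|q_j-\psi(\alpha_j)|\le4N^{5/2}/u_j.
\]
We may subtract an integer multiple of $g_l$ from $\psi$, and the same multiple of $g_l(\alpha_j)$ from each $q_j$. This preserves the condition $q\cdot y\notin\Z$, because $g_l([y])=\nu_l-g_l(z^0)\in\Z$. Doing so for $l=k,\dots,1$ and using \eqref{eq:triangular}, we arrange that $0\le t_l<1$ for all $l$.

Next we round the entries of $\xi$ and $t$ towards zero, to multiples of $1/(GM)$. This makes $\psi$ admissible, and changes its values by at most $(m+k(H+1))/(GM)\le1/M\le1/u_j$. Therefore
\[
|q_j-\psi(\alpha_j)|\le4N^3/u_j<1/2.
\]
It follows that $g(\alpha_j)=q_j$, that \eqref{eq:local} holds, and that $g(x')=g(z^0)+q\cdot y\notin\Z$.
\end{proof}

\subsection{Choosing the anchors}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
We maintain a list with three parts:
\begin{itemize}
\item the basic anchors;
\item a \defi{frame}, which is a set of anchors $(\alpha,u,x)$ whose vectors $u\cdot v(\alpha)$ form a basis of $V$, and which is initially a second copy of the basic anchors;
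\item a sequence of \defi{extra anchors}, initially empty.
\end{itemize}
Apply Lemma~\ref{lem:attempt} to the list. If it gives a vector $z$, we stop. Otherwise we test \eqref{eq:flat} by linear programming, and stop if it holds.

If \eqref{eq:flat} fails, we obtain a violating $x\in\Pi$ with at most $R+1$ non-zero entries. For one of them we have $x_\alpha|\theta(\alpha)|>W/(R+1)$. Setting $u=\lfloor x_\alpha\rfloor\ge x_\alpha/2$, we get
\begin{equation}\label{eq:violate}
u|\theta(\alpha)|>W/(2R+2)\ge4N^5.
\end{equation}
Since $|\theta|\le1/2$, the triple $(\alpha,u,x)$ is an anchor. We expand $u\cdot v(\alpha)$ in the basis given by the frame. If some coefficient lies outside $[-2,2]$, we exchange the corresponding member of the frame for the new anchor, and delete all extra anchors. If not, we append the new anchor to the extra ones. We then repeat.

Each change of frame at least doubles the absolute value of its determinant. Since $u\le M$ for every anchor, there are polynomially many changes. To finish the proof, we show that fewer than $s=N-2R$ anchors can be appended while the frame stays the same. This also shows that the list never has more than $N$ members.

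Suppose that $s$ anchors are appended in succession. Let $\alpha_i,u_i$ be their columns and integers, and let $\psi^{(i)},g^{(i)},\theta^{(i)}$ be the functions that produced them. The $2^s$ subset sums of the functions $g^{(i)}$ have at most $(2NG+1)^R$ distinct restrictions to the columns of the frame. By \eqref{eq:N}, there is a non-zero $\kappa\in\{0,\pm1\}^s$ such that $\sum\kappa_jg^{(j)}$ vanishes on these columns.

Put $\Psi=\sum\kappa_j\psi^{(j)}$. On the columns of the frame we have $\Psi=-\sum\kappa_j\theta^{(j)}$. So \eqref{eq:local} gives $u|\Psi(\alpha)|\le4sN^3$ for each $(\alpha,u,x)$ in the frame. Now $\Psi$ is a linear function of $v$, and $u_i\cdot v(\alpha_i)$ has coefficients in $[-2,2]$ with respect to the frame. Therefore
\[
u_i|\Psi(\alpha_i)|\le2R\cdot4sN^3\quad\text{for all }i.
\]
Let $i$ be the least index with $\kappa_i\ne0$. For $j>i$, the $i$-th extra anchor was already in the list when $\psi^{(j)}$ was produced, so $u_i|\theta^{(j)}(\alpha_i)|\le4N^3$. Moreover,
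\[
\kappa_i\theta^{(i)}(\alpha_i)+\sum_{j>i}\kappa_j\theta^{(j)}(\alpha_i)+\Psi(\alpha_i)=\sum_j\kappa_jg^{(j)}(\alpha_i)\in\Z.
\]
Hence the distance from $\theta^{(i)}(\alpha_i)$ to $\Z$ is at most $(2R+1)\cdot4sN^3/u_i\le4N^5/u_i$. This distance equals $|\theta^{(i)}(\alpha_i)|$, which contradicts \eqref{eq:violate}.
\end{proof}

We can now say what is done at a node, once Proposition~\ref{prop:discard} has been applied. In case (a) of Theorem~\ref{thm:dichotomy}, we return $z$ if it is acceptable, and abandon the node otherwise. In case (b), the functions $h_1,\dots,h_k$ are constant on $\Pi$, so \eqref{eq:flat} yields
\begin{equation}\label{eq:width}
|g(x)-g(x')|\le6\delta H+2W\le3W\quad\text{for all }x\in\Pi.
\end{equation}
If $k<2m-1$, we create a child with $g_{k+1}=g$ and the current set $X$, for each integer $\nu_{k+1}$ within distance $3W$ of $g(x')$. If the node is good, then by \eqref{eq:width} so is one of its children. If $k=2m-1$, we abandon the node.

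\section{The depth of the search}\label{sec:depth}

It remains to carry out {\bf Step 4}. The idea is that each $h_i$ is very close to a linear function of the $m$ coordinates of $a$. If there are $2m$ such functions, this forces an exact linear relation among the integer-valued functions $g_i$.

\begin{proposition}\label{prop:depth}
Case (b) of Theorem~\ref{thm:dichotomy} does not occur at a good node of depth $2m-1$.
\end{proposition}

\begin{proof}
Suppose that it does. Along the branch leading to this node, all of whose nodes are good, we obtain functions $g_1,\dots,g_{2m}$ satisfying \eqref{eq:triangular}. Let $X_i$ be the set of columns at the time when $g_i$ was produced, so that $X_1\supseteq\dots\supseteq X_{2m}$. Combining \eqref{eq:heavy} with \eqref{eq:flat}, we get
\begin{equation}\label{eq:small}
|\theta_i|\le W/U=1/(5mE)\quad\text{on }X_i.
\end{equation}

For $\kappa\in\Z^{2m}$ we have
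\[
\sum_i\kappa_ig_i=\sum_l\sigma_lh_l,\quad\text{where }\sigma_l=\kappa_l+\sum_{i>l}\kappa_it_{il}.
\]
Choosing $\kappa_{2m},\dots,\kappa_1$ in turn, we see that exactly $E^{2m}$ vectors $\kappa$ satisfy $0\le\sigma_l<E$ for all $l$. For each of them, $\sum\sigma_l\xi_l$ lies in $[-2mEH,2mEH]^m$. This cube is a union of $(8m^2EH)^m<E^{2m}$ cubes of side $1/(2m)$. Taking the difference of two vectors that fall in the same small cube, we find $\kappa\ne0$ such that
\[
|\sigma_l|<E\text{ for all }l,\qquad\Bigl\|\sum_l\sigma_l\xi_l\Bigr\|_1\le\frac12.
\]
Let $i$ be the largest index with $\kappa_i\ne0$. Then $\sigma_l=0$ for $l>i$. By \eqref{eq:triangular} and \eqref{eq:small}, every $\alpha\in X_i$ satisfies
\[
\Bigl|\sum_{l\le i}\kappa_lg_l(\alpha)\Bigr|\le\frac12+2mE\cdot\frac1{5mE}<1.
\]
The sum is an integer, so $\sum_{l\le i}\kappa_lg_l$ vanishes on $X_i$.

Let $x'$ be the point that was produced together with $g_i$. Both $x'$ and $z^*$ are supported on $X_i$, and $g_l(x')=\nu_l=g_l(z^*)$ for $l<i$. Evaluating the relation at $x'-z^*$ gives $g_i(x')=g_i(z^*)\in\Z$, a contradiction.
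\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heavy}]
The tree has depth less than $2m$, and each node has at most $6W+1$ children. It therefore has $(m/\eps)^{O(m)}$ nodes. Each node adds polynomially many short inequalities to the description of $X$. The sizes of the numbers do not build up along a branch, because $|g_i|\le G$, $|\nu_i|\le GM+3W$, and the coefficients in Definition~\ref{def:admissible} have the fixed denominator $GM$. Exploring the whole tree is thus fast. We give up if no node returns a vector.

If $z^*$ exists, we follow good nodes starting from the root. Their relaxations are non-empty. By Proposition~\ref{prop:depth} we arrive at a good node where case (b) does not occur, and this node returns an acceptable vector.
\end{proof}

By Section~\ref{sec:light}, this completes the proof of Theorem~\ref{thm:main}.

\section{Partitioning problems and optimality}\label{sec:applications}

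\subsection{Applications}

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
As columns we take the possible contents of a bin, that is, the vectors $y\in\Z_{\ge0}^m$ with $\sum y_iw_i\le(1,\dots,1)$. We let $c(y)=1$ and $a(y)=(\|w_i\|\,y_i)_{i\le m}$, so that $\|a(y)\|\le1$. Put
\[
k=\lceil1/\eps\rceil,\qquad\eta=1/(mk),\qquad u_i=\lfloor\eta/\|w_i\|\rfloor.
\]
The balls counted by $k\ul u$ fit in one bin, so
\begin{equation}\label{eq:onebin}
\OPT(\ul d)\le\OPT(\ul d+\ul u)\le\dots\le\OPT(\ul d+k\ul u)\le\OPT(\ul d)+1.
\end{equation}

Apply Theorem~\ref{thm:main} with accuracy $\eta$ and target $(\|w_i\|(d_i+u_i))_{i\le m}$. It returns a vector whenever $\gamma\ge\OPT(\ul d+\ul u)$, and it does not when $\gamma=-1$. By bisection we find an integer $\gamma$ such that it returns a vector for $\gamma$ but not for $\gamma-1$. Then $\gamma\le\OPT(\ul d+\ul u)$.

The returned vector is a packing in at most $\gamma$ bins. It contains $d_i'$ balls of weight $w_i$, where $\|w_i\|\cdot|d_i'-d_i-u_i|\le\eta$. By integrality $|d_i'-d_i-u_i|\le u_i$, so $d_i'\ge d_i$. We remove the surplus balls, which requires splitting at most one group of identical bins for each weight. The result is a packing of $\ul d$ in at most $\OPT(\ul d+\ul u)\le\OPT(\ul d)+1$ bins.

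This packing is optimal unless $\OPT(\ul d+\ul u)>\OPT(\ul d)$, which cannot happen if $\ul u=0$. If $\ul u\ne0$, then by \eqref{eq:onebin} it happens for at most one term of any progression $\ul d,\ul d+\ul u,\dots,\ul d+(k-1)\ul u$. All but $O(n^{m-1})$ of the lattice points of $[0,n]^m$ can be partitioned into such progressions. The exceptional set therefore has upper density at most $1/k\le\eps$.
\end{proof}

The same proof applies to the cutting stock problem, where $\rho=1$ and there are arbitrarily many kinds of bins, each with its own capacity and positive integer cost, and each in unlimited supply. We scale the largest capacity to $1$ and use one polytope for each kind. In time $m^{O(m)}L^{O(1)}$ we obtain a solution whose cost exceeds the optimum by at most the cost of one largest bin. The exact problem is NP-hard already for eight weights \cite{KZ}.

\begin{proof}[Proof of Corollary~\ref{cor:raicu}]
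The case $w_1=w_n$ is trivial. An assignment is a non-negative integer $n\times n$ matrix with all row and column sums equal to $d$. By K\"onig's theorem, these matrices are precisely the sums of $d$ permutation matrices. We apply Theorem~\ref{thm:main}, with zero costs and $\gamma=0$, to the explicit list of $n!$ columns
\[
\Bigl(1,\ \frac{w_{\sigma(1)}-w_n}{w_1-w_n},\ \dots,\ \frac{w_{\sigma(n)}-w_n}{w_1-w_n}\Bigr),\qquad\sigma\in\mathfrak S_n,
\]
and to $Q=\{(d,y_1,\dots,y_n):y_i\le(C_i-dw_n)/(w_1-w_n)\}$. Since $\eps<1$, a returned vector uses exactly $d$ columns.
\end{proof}

\subsection{The running time is optimal}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
Knop, Pilipczuk and Wrochna \cite{KPW} proved that under ETH, one cannot decide in time $2^{o(m\log m)}$ whether $Az=b$ has a solution $z\in\Z_{\ge0}^n$. This holds even when $A\in\{0,1\}^{m\times n}$, $b\in\Z_{\ge0}^m$, and $n,\|b\|=O(m\log m)$. For such a system, a solution with error $1/2$ is exact. This proves the first assertion.

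For the second, assume that $m\ge2$ and that no column $A_j$ is zero. Any solution then has $\|b\|\le\sum z_j\le\|b\|_1$. For each integer $K$ in this range, consider $2m$ kinds of balls with multiplicities $(b,K\mathbf 1-b)$. Allow a bin to contain a single ball, or any subset of one of the $m$-element sets with indicator vectors $(A_j,\mathbf 1-A_j)$. There are $mK$ balls, so at least $K$ bins are needed. Moreover, $K$ bins suffice if and only if $Az=b$ has a solution with $\sum z_j=K$.

Now take two disjoint copies of this instance, and forbid bins that mix the copies. The optimum is $2K$ if there is such a solution, and at least $2K+2$ if there is not. A packing with at most $\OPT+1$ bins distinguishes these cases.

This is an instance of vector bin packing with $4m$ weights. Indeed, the contents $y$ of a bin are allowed if and only if $y_i\le1$ for all $i$, and $\sum_{i\in I}y_i/(|I|-1)\le1$ for every forbidden set $I$. The instance has length $L=2^{O(m)}$. An algorithm with running time $m^{o(m)}L^{O(1)}$, applied for each $K$, would thus contradict \cite{KPW}.
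\end{proof}

\section{Open questions}\label{sec:open}

Theorem~\ref{thm:optimal} uses weights with many coordinates. For $\rho=1$, a polynomial dependence on $m$ is excluded by \cite{OAI} unless $\mathrm P=\mathrm{NP}$, but we have not shown that $m^{O(m)}$ is optimal.

\begin{question}
Can classical bin packing be solved with $\OPT+1$ bins in time $2^{O(m)}L^{O(1)}$?
\end{question}

If there are $\tau$ kinds of bins, each in limited supply, then every kind needs its own equation, and Theorem~\ref{thm:main} gives the factor $((m+\tau)/\eps)^{O(m+\tau)}$.

\begin{question}
Can the dependence on $\tau$ be made polynomial, while keeping the factor $(m/\eps)^{O(m)}$?
\end{question}

Finally, Corollary~\ref{cor:raicu} is an algorithmic test and not a closed formula. It does not decide whether the correction terms in \cite{Ra} are optimal for repeated weights.

\end{document}
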